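\documentclass[letterpaper,12pt]{amsart}
\advance\oddsidemargin by-0.5in
\advance\evensidemargin by-0.5in
\advance\textwidth by 1in
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\OO}{\mathcal{O}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\side}{side}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\avg}{avg}
\theoremstyle{definition}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{algorithm}[subsection]{Algorithm}
\theoremstyle{plain}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Rademacher's converse under a differential constraint]{The converse of Rademacher's theorem under a differential constraint}
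\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct one compact null set in $\R^n$ that contains a point value of every bounded field satisfying a linear differential constraint, of any order, provided a cone defined by the symbol has interior points. We also give a convexity condition under which no null set has this property. Together the two criteria decide the converse of Rademacher's theorem for every system of closed differential forms. For example, it holds for closed $2$-forms exactly when $n$ is even. It holds for symmetric gradients and fails for divergence-free Lipschitz vector fields.
\end{abstract}

\section{Introduction}

\subsection{Background}
By Rademacher's theorem, a Lipschitz map $f\colon\R^n\to\R^m$ is differentiable outside a Lebesgue null set. The converse asks whether every null set lies inside the non-differentiability set of some such map. For $n=m=1$ it is true, and Zahorski \cite{Z} described the exceptional sets exactly.

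For $n\ge2$ and $m=1$ the converse is false: Preiss \cite{P} found a null set in which every Lipschitz function has a point of differentiability. Dor\'e and Maleva \cite{DM} showed that such a set can be compact, and its dimension was later reduced to one \cite{DM2,DyM}. Preiss and Speight \cite{PS} disproved the converse for all $m<n$. For $m\ge n$ it is true, by work of Alberti, Cs\"ornyei and Preiss \cite{ACP} and a theorem announced by Cs\"ornyei and Jones \cite{CJ}. The related mapping problem of Laczkovich was recently solved by G\'asp\'ar \cite{G}.

The derivative of a Lipschitz map is a bounded curl-free field. The map is differentiable at $x$ exactly when the blow-ups of this field at $x$ converge weakly to a constant, in which case we say that the field \emph{has a value} at $x$. In this form the question makes sense for any linear differential constraint. The corresponding step for singular \emph{measures} was taken by De Philippis and Rindler \cite{DPR}, whose theorem on general constraints yields the converse of Rademacher's theorem for measures. For \emph{sets}, the results above concern only the curl.

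In this paper we treat general constraints and identify the algebra behind the threshold $m<n$. We prove the following, for $n\ge2$; the terms are defined in Subsection~\ref{prelim}.

\begin{enumerate}
\item[(A)] There is a compact null set $S\subseteq\R^n$ with the following property. If $\A$ is a homogeneous operator with constant coefficients whose cone $\Sigma(\A)$ has an interior point, then every bounded solution of $\A v=0$ has a value at some point of $S$ (Theorem~\ref{thmA}).
\item[(B)] If $\B$ is a flexible first order operator, then for every null set $E$ some bounded field $\B u$ has a value at no point of $E$ (Theorem~\ref{thmB}).
\item[(C)] For systems of closed forms, one of (A) and (B) always applies. The converse of Rademacher's theorem fails in exactly three cases: fewer than $n$ forms of degree one, a single form of degree $n-1$, and a single form of degree two in odd dimension (Theorem~\ref{thmforms}).
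\end{enumerate}

Bounded closed forms are the derivatives of Whitney's flat forms \cite{W}, which are the analogues of Lipschitz functions in higher degree. The case of $1$-forms in (C) gives self-contained proofs of the main theorems of \cite{DM} and \cite{PS}, with one compact set for both, and of the converse for $m\ge n$. We claim no priority for that case. To our knowledge the general criteria and the classification are new.

\subsection{}
The earlier arguments depend on the field being a gradient. The proofs in \cite{P,DM,PS} restrict a Lipschitz map to lines or planes and maximise a directional derivative. A bounded solution of $\A v=0$ cannot in general be restricted to a line or a plane, so these proofs have no starting point. The non-differentiable maps of \cite{ACP} are assembled from width functions, which are defined by a supremum over curves, and no such formula is available for a general potential. We use only averages over cubes in (A), and only duality and the heat equation in (B).

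\subsection{Preliminaries}\label{prelim}
Throughout, $n\ge2$, and $W,W',Y$ are finite dimensional Euclidean spaces. We write $|E|$ for Lebesgue measure and $\avg$ for a mean over a set or a finite family.

A field $v\in L^\infty(\R^n;W)$ \emph{has the value $A\in W$ at $x$} if
\[
\lim_{r\to0}\int\phi(y)\bigl(v(x+ry)-A\bigr)\,dy=0
\qquad\text{for all }\phi\in C^1_c(\R^n).
\]
This is the point value of \L ojasiewicz \cite{L}. It is enough to consider $\phi$ supported in $[-1,1]^n$. Every bounded field has a value at each of its Lebesgue points. By the Arzel\`a--Ascoli theorem, a Lipschitz map $f$ is differentiable at $x$ if and only if $Df$ has a value at $x$.

Let $\A=\sum_{|\alpha|=l}A_\alpha\partial^\alpha$, where $l\ge1$ and the $A_\alpha\colon W\to W'$ are linear. A field is \emph{$\A$-free} if $\A v=0$ in distributions. With $\A(\xi)=\sum\xi^\alpha A_\alpha$, put
\[
\Sigma(\A)=\bigcup_{|\xi|=1}\bigl(\ker\A(\xi)\bigr)^\perp
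=\{\A(\xi)^*\lambda : |\xi|=1,\ \lambda\in W'\}.
\]
For the curl on $m\times n$ matrices this is the set of matrices with non-trivial kernel, which has interior points exactly when $m<n$.

Let $\B=\sum_{i=1}^nB_i\partial_i$, where the $B_i\colon Y\to W$ are linear, and put $\B(\xi)=\sum\xi_iB_i$. We call $\B$ \emph{flexible} if there are $c>0$ and a compact subset $\OO$ of the unit sphere of $W$, whose convex hull $K$ has $0$ in its interior, such that
\begin{equation}\label{flex}
\begin{gathered}
\text{for every $O\in\OO$ and every unit vector $\xi$ there is $B\in K$ with}\\
B-O\in\operatorname{range}\B(\xi)\quad\text{and}\quad|B-O|\ge c.
\end{gathered}
\end{equation}

\subsection{Construction}
For (A) we choose a decreasing sequence of dyadic cubes. We measure progress by a convex quadratic function of the average of $v$ over the current cube, chosen so that its gradient $N$ always lies in $\Sigma(\A)$. Then there is a direction $\xi$ in which $N\cdot v$ cannot oscillate. Discarding every second slab of a fine family of slabs orthogonal to $\xi$ therefore costs almost nothing, and a long run of such steps leads into a very small set. A run is interrupted only when the quadratic function can be increased by a definite amount, and this cannot happen often.

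Increasing a function of the derivative, and controlling intermediate scales by a maximal function, are ideas of \cite{P}, also used in \cite{DM,PS}. The slabs take the place of the singular doubling measure of \cite{PS}. The perturbations that force convergence are a variant of those in \cite{BP}; compare also the game in \cite{MZ}.

For (B) we must change the field by a definite amount on an open set of small measure, keeping its values near $K$. By the Hahn--Banach theorem this reduces to an inequality for integrable solutions of the adjoint equation. As in \cite{DPR}, the point is that this equation is elliptic away from its wave cone. The inequality is of the kind predicted by Bouchitt\'e's vanishing mass conjecture \cite{Bo}, for which see also \cite{GR}. We prove the form we need directly and make no priority claim for it.

\subsection{Structure of the paper}
Section~\ref{secset} defines $S$ and proves the averaging property of slabs. In Section~\ref{secpoint} we find a point of $S$ at which a given field has a value, which proves (A). Section~\ref{secpert} contains the perturbation lemma and the proof of (B). In Section~\ref{secmain} we deduce (C) and treat further classical operators. We also show there that Zahorski's description has no analogue for maps $\R^n\to\R^m$ with $m<n$, whatever notion of smallness replaces ``null''.

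\subsection{Related questions}
Our two criteria are not known to be complementary for all operators. For a first order $\B$, the cone of those $P$ for which $\xi\mapsto\B(\xi)^*P$ is not injective is algebraic, so it is either $W$ or nowhere dense. We do not know whether the conclusion of (B) always holds in the second case. Potentials of higher order are not covered by (B), and we have not tried to reduce the dimension of $S$.

\section{The set}\label{secset}

Put $\gamma=1/(6n)$ and $\theta_k=2^{-\gamma k}$ for $k\ge1$. Choose a set $\Xi_k$ of at most $C(n)\theta_k^{-3(n-1)}$ unit vectors such that every unit vector is within $\theta_k^3$ of one of them.

Let $\Lambda_j=2^{n(j+1)}$ and $a_1=b_1=1$, and define
\[
p_j=b_j+j^2,\qquad a_{j+1}=p_j+j,\qquad b_{j+1}=a_{j+1}+(2j+2)2^j\Lambda_j^2 .
\]
A \emph{$j$-cube} is a closed dyadic cube of side $2^{-a}$ with $a_j\le a\le b_j$. For a unit vector $\xi$ consider the closed union of slabs
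\[
H_{j,\xi}=\{x\in\R^n : 2^{p_j}\,\xi\cdot x\in\Z+[0,\tfrac12]\}.
\]
Define
\[
S_k=\bigcup_{1\le j\le\theta_k^{-3}}\ \bigcup_{\xi\in\Xi_k}\ \bigcap_{i=j}^{j+k-1}H_{i,\xi},
\qquad
S=\{0\}\cup\bigcup_{k_0\ge1}\Bigl([0,2^{-a_{k_0}}]^n\cap\bigcap_{k\ge k_0}S_k\Bigr).
\]

\begin{lemma}
The set $S$ is compact and has measure zero.
\end{lemma}

\begin{proof}
Each $S_k$ is closed and the cubes $[0,2^{-a_{k_0}}]^n$ shrink to the origin, so $S$ is compact.

Up to a null set, $\bigcap_{i=j}^{j+k-1}H_{i,\xi}$ is defined by the vanishing of $k$ distinct binary digits of the fractional part of $\xi\cdot x$. It therefore meets $[0,1]^n$ in measure at most $C(n)2^{-k}$. Hence
\[
|S_k\cap[0,1]^n|\le C(n)\theta_k^{-3n}2^{-k}=C(n)2^{-k/2},
\]
and each set in the union defining $S$ is null.
\end{proof}

Let $Q$ be a $j$-cube and let $a\ge a_{j+1}$. Denote by $\C=\C(Q,a)$ the family of dyadic cubes $P\subseteq Q$ of side $2^{-a}$ with
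\[
\dist(P,\partial Q)\ge2^{-j}\side(Q),
\]
and by $\C_\xi$ the family of those $P\in\C$ that lie in $H_{j,\xi}$. Since $2^{-a}\le2^{-j}\side(Q)$, the cubes of $\C$ cover all of $Q$ except a proportion $O(2^{-j})$. For a cube $P$ we write $v_P=\avg_Pv$.

\begin{lemma}\label{lemslab}
If $j$ is large, depending only on $n$, then the cubes of $\C_\xi$ cover at least a third of $Q$. Suppose moreover that $v$ is $\A$-free with $|v|\le1$, and that $N=\A(\zeta)^*\lambda$ with $|\zeta|=1$ and $|\lambda|\le\Gamma$. Then
\[
\Bigl|\avg_{P\in\C}N\cdot v_P-N\cdot v_Q\Bigr|+
\Bigl|\avg_{P\in\C_\xi}N\cdot v_P-N\cdot v_Q\Bigr|
\le C\bigl(2^{-j}+|\xi-\zeta|\bigr),
\]
where $C$ depends only on $n$, $\A$ and $\Gamma$.
\end{lemma}

\begin{proof}
The estimate for $\C$ is clear. Put $h=2^{-p_j}$ and $R=\side(Q)$, so that $h\le2^{-j^2}R$. Let $\chi$ be the $1$-periodic function equal to $1$ on $[0,\frac12]$ and to $-1$ on $(\frac12,1)$.

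Integrating first in a coordinate $x_i$ with $|\xi_i|\ge n^{-1/2}$, we see that the mean of $\chi(\xi\cdot x/h)$ over $Q$ is $O(h/R)$. The cubes of side $2^{-a}$ that meet $\partial H_{j,\xi}$ cover a proportion $O(2^{-a}/h)=O(2^{-j})$ of $Q$. So the union of $\C_\xi$ differs from $Q\cap H_{j,\xi}$ by a set of measure $O(2^{-j})|Q|$, and it covers a proportion $\frac12+O(2^{-j})$ of $Q$. It remains to prove that
\begin{equation}\label{nocorr}
\avg_Q\,\chi(\xi\cdot x/h)\,N\cdot v=O\bigl(2^{-j}+|\xi-\zeta|\bigr).
\end{equation}

Let $X$ be a periodic function with $X^{(l)}=\chi$, where $l$ is the order of $\A$. Take a smooth $\phi\colon\R^n\to[0,1]$ supported in $Q$, equal to $1$ outside a proportion $O(2^{-j})$ of $Q$, and satisfying $|D^i\phi|\le C(2^j/R)^i$ for $i\le l$. Test the equation $\A v=0$ against
\[
h^l\phi(x)X(\xi\cdot x/h)\lambda.
\]
This is allowed because the function is compactly supported and belongs to $W^{l,\infty}$. The terms in which a derivative falls on $\phi$ are pointwise $O(2^jh/R)=O(2^{-j})$. Thus
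\[
\avg_Q\,\phi\,\chi(\xi\cdot x/h)\,\bigl(\A(\xi)^*\lambda\bigr)\cdot v=O(2^{-j}).
\]
Since $\A(\xi)^*\lambda=N+O(|\xi-\zeta|)$, we obtain \eqref{nocorr}.
\end{proof}

\section{A point at which the field has a value}\label{secpoint}

\begin{theorem}\label{thmA}
Suppose that $\Sigma(\A)$ has an interior point. Then every bounded $\A$-free field on $\R^n$ has a value at some point of $S$.
\end{theorem}

The proof occupies this section. We may assume $|v|\le1$. The sets
\[
\Sigma_\Gamma=\{\A(\zeta)^*\lambda:|\zeta|=1,\ |\lambda|\le\Gamma\}=\Gamma\Sigma_1
\]
are compact and exhaust $\Sigma(\A)$. By Baire's theorem we can fix $\Gamma$ and $N_*\in W$ such that $\Sigma_\Gamma$ contains the closed ball of radius $8$ about $N_*$.

We first prepare a single step. Write $v_a$ for the function equal to $v_P$ on each dyadic cube $P$ of side $2^{-a}$. Let $Q$ be a $j$-cube and let $A_0\in W$ satisfy $|A_0|\le1$.

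The interval $[a_{j+1},b_{j+1}]$ splits into $2^j\Lambda_j^2$ intervals of length $2j+2$, and the corresponding increments of the martingale $(v_a)$ are orthogonal in $L^2(Q)$. So we can choose $a\in[a_{j+1},b_{j+1}]$ such that, with $a'=a+2j+2$,
\begin{equation}\label{quiet}
\Lambda_j^2\avg_Q|v_{a'}-v_a|^2\le2^{-j}.
\end{equation}
For this $a$ let $\C=\C(Q,a)$; its members are $(j+1)$-cubes. Put
\[
V=\avg_Q|v_a-A_0|^2,\qquad
\Psi=1_Q\bigl(|v_a-A_0|+\Lambda_j|v_{a'}-v_a|\bigr).
\]
For $P\in\C$ let $M(P)$ be the supremum of the means of $\Psi$ over all axis-parallel cubes containing $P$.

\begin{lemma}\label{lemstep}
Let $j$ be large as in Lemma~\ref{lemslab}.
\begin{enumerate}
\item[(i)] The mean of $M(P)^2$ over $\C$, or over any $\C_\xi$, is at most $C_1(V+2^{-j})$, where $C_1=C_1(n)$.
\item[(ii)] If $x\in P\in\C$ and $2^{-j-1}\side(P)\le r\le2^{-j}\side(Q)$, then for each $\phi\in C^1_c(\R^n)$ supported in $[-1,1]^n$,
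\[
\Bigl|\int\phi(y)\bigl(v(x+ry)-A_0\bigr)\,dy\Bigr|\le C(n,\phi)\bigl(M(P)+2^{-j}\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
On $P$, the number $M(P)$ is at most the uncentred maximal function of $\Psi$. By \eqref{quiet}, $\avg_Q\Psi^2\le2(V+2^{-j})$. The $L^2$ maximal inequality now gives (i), since each of the families covers at least a third of $Q$.

For (ii), note that the cube $I=x+[-r,r]^n$ lies in $Q$. If $r\ge\side(P)$, then $P\subseteq I$, and so $\avg_I|v_{a'}-A_0|\le M(P)$.

If $r<\side(P)$, then $I$ lies in the concentric triple $3P\subseteq Q$. The function $v_a$ is constant on each of the $3^n$ dyadic cubes that form $3P$, so $|v_a-A_0|\le3^nM(P)$ almost everywhere on $3P$. Also
\[
\avg_I|v_{a'}-v_a|\le\Bigl(\frac{3\side(P)}{2r}\Bigr)^n\frac{M(P)}{\Lambda_j}\le3^nM(P).
\]
In both cases, then, $\avg_I|v_{a'}-A_0|\le2\cdot3^nM(P)$.

Finally, $v-v_{a'}$ has mean zero on each dyadic cube of side $2^{-a'}$, and $2^{-a'}\le2^{-j-1}r$. Replacing $v$ by $v_{a'}$ thus changes the integral in (ii) by at most $C(n,\phi)2^{-j}$.
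\end{proof}

Fix $\kappa=\kappa(n)>0$ such that
\[
\kappa C_1\le\tfrac12\qquad\text{and}\qquad1+4\kappa C_1\le2^\gamma .
\]
Given points $Z_1,Z_2,\dots$ in the closed unit ball of $W$, called \emph{centres}, consider the quadratic function
\[
\Phi(A)=N_*\cdot A+2|A|^2-\sum_{i\ge1}2^{-i}|A-Z_i|^2 .
\]
For $|A|\le1$ we have $|\Phi(A)|\le|N_*|+6$ and $|\nabla\Phi(A)-N_*|\le8$. In particular $\nabla\Phi(A)\in\Sigma_\Gamma$. Moreover
\begin{equation}\label{taylor}
\Phi(A')=\Phi(A)+\nabla\Phi(A)\cdot(A'-A)+|A'-A|^2 .
\end{equation}

We now choose a decreasing sequence of $j$-cubes $Q_j$, $j\ge k_0$, where $k_0$ is large and depends only on $n$, $\A$, $\Gamma$ and $N_*$. The passage from $Q_j$ to $Q_{j+1}$ is a \emph{step}. Steps are grouped into \emph{runs}, and runs into \emph{stages} $k=k_0,k_0+1,\dots$. We begin with $Q_{k_0}=[0,2^{-a_{k_0}}]^n$ and with all centres equal to $0$.

\begin{algorithm}\label{alg}
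A run in stage $k$ proceeds as follows, with $\theta=\theta_k$.
\begin{enumerate}
\item[(1)] Let $A_0$ be the average of $v$ over the current cube and let $N=\nabla\Phi(A_0)$. Write $N=\A(\zeta)^*\lambda$ with $|\zeta|=1$ and $|\lambda|\le\Gamma$, and choose $\xi\in\Xi_k$ with $|\xi-\zeta|\le\theta^3$. These data are kept throughout the run. For any cube $P$ put
\[
d(P)=\theta^2-N\cdot(v_P-A_0).
\]
\item[(2)] Form $\C$, $V$ and $M$ from the current cube $Q_j$ and $A_0$. If some $P\in\C$ satisfies
\begin{equation}\label{gain}
|v_P-A_0|^2-\kappa M(P)^2\ge d(P),
\end{equation}
take it as $Q_{j+1}$ and go to (4). The run is then called \emph{interrupted}.
\item[(3)] Otherwise take as $Q_{j+1}$ a cube $P\in\C_\xi$ minimising $d(P)+2\kappa M(P)^2$. If the run now has $k$ steps, call it \emph{complete} and go to (4). If not, return to (2).
\item[(4)] Let $A$ be the average of $v$ over the current cube. Replace by $A$ every centre $Z_i$ with $|A-Z_i|>1/i$. Begin a new run, in stage $k$ if this run was interrupted and in stage $k+1$ if it was complete.
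\end{enumerate}
\end{algorithm}

Every step of stage $k$ has index $j\ge k$, so that $2^{-j}\le\theta_k^3$. Put
\[
\omega_k=(k+1)2^{-\gamma k},
\]
and note that $\sum_k\omega_k<\infty$.

\begin{lemma}\label{lemrun}
If $k_0$ is large enough, then every cube $P$ chosen by rule \textup{(3)} in stage $k$ satisfies $d(P)\le\omega_k$ and $\kappa M(P)^2\le\omega_k$.
\end{lemma}

\begin{proof}
Let $D_i=(i+1)2^{\gamma i}\theta^2$, an increasing sequence with $D_k=\omega_k$. At the start of the run the current cube has $d=\theta^2=D_0$. We show that if $d(Q_j)\le D_i$ and rule (3) selects $P$, then both $d(P)$ and $\kappa M(P)^2$ are at most $D_{i+1}$.

Inequality \eqref{gain} fails for every cube of $\C$. Average its negation over $\C$ and use Lemmas~\ref{lemslab} and~\ref{lemstep}(i). This gives
\[
V-\kappa C_1V\le d(Q_j)+O(\theta^3),
\qquad\text{so}\qquad V\le2D_i+O(\theta^3).
\]
The minimum in rule (3) is at most the mean over $\C_\xi$. By the same two lemmas,
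\begin{align*}
d(P)+2\kappa M(P)^2&\le d(Q_j)+2\kappa C_1V+O(\theta^3)\\
&\le(1+4\kappa C_1)D_i+O(\theta^3)\le2^\gamma D_i+\theta^2\le D_{i+1},
\end{align*}
provided $k_0$ is large. In particular $d(P)\le D_{i+1}$. The failure of \eqref{gain} for $P$ gives $d(P)>-\kappa M(P)^2$, and so $\kappa M(P)^2\le D_{i+1}$ too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
At the beginning and end of each run, call $\Phi(v_Q)$ the \emph{score}, where $Q$ is the current cube. By \eqref{taylor}, a run of stage $k$ that ends at the cube $P$ changes the score by
\[
\theta_k^2-d(P)+|v_P-A_0|^2 .
\]
There are three kinds of change.
\begin{itemize}
\item An interrupted run raises the score by at least $\theta_k^2+\kappa M(P)^2$, by \eqref{gain}.
\item A complete run lowers it by at most $\omega_k$, by Lemma~\ref{lemrun}. Each stage has at most one such run.
\item Replacing the centre $Z_i$ in rule (4) raises it by at least $2^{-i}i^{-2}$.
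\end{itemize}
The score is bounded by $|N_*|+6$ in absolute value. Hence all the increases together amount to at most
\[
C_0=2|N_*|+12+\sum_{k\ge1}\omega_k ,
\]
a number independent of $k_0$. We draw three conclusions.

First, stage $k$ has at most $C_0\theta_k^{-2}$ interrupted runs, so it ends with a complete run. That run begins at an index
\[
j\le k+k^2\bigl(C_0\theta_k^{-2}+1\bigr)\le\theta_k^{-3},
\]
if $k_0$ is large. Its steps use a single $\xi\in\Xi_k$, and $Q_{i+1}\subseteq H_{i,\xi}$ for $j\le i\le j+k-1$. The common point $x$ of the cubes $Q_j$ therefore lies in $S_k$ for every $k\ge k_0$. As it also lies in $Q_{k_0}$, we have $x\in S$.

Second, each centre $Z_i$ is replaced only finitely many times. After its last replacement, the vectors $A_0$ of all later runs are within $1/i$ of $Z_i$. So these vectors converge to some $A\in W$.

Third, the numbers $M(Q_{j+1})$ attached to the chosen cubes tend to zero. For steps made by rule (3) this follows from Lemma~\ref{lemrun}. For steps made by rule (2) their squares have a finite sum.

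The intervals $[2^{-j-1}\side(Q_{j+1}),\,2^{-j}\side(Q_j)]$ cover all small $r>0$. By Lemma~\ref{lemstep}(ii), $v$ has the value $A$ at $x$.
\end{proof}

\section{A perturbation lemma}\label{secpert}

Let $\B$ be a first order operator as in Subsection~\ref{prelim}. In this section $\Sigma$ denotes the closed cone
\[
\Sigma=\{P\in W:\B(\xi)^*P=0\text{ for some unit vector }\xi\}.
\]
We begin with the inequality to which the perturbation lemma is dual. We write $g^+=\max(g,0)$.

\begin{lemma}\label{lemdual}
For all $\e,\delta>0$ there are $L,m_0>0$ with the following property. Let $g\colon W\to\R$ be convex, positively homogeneous, $2$-Lipschitz and non-negative on $\Sigma$, and let $U\subseteq\R^n$ be measurable with $|U|<m_0$. If the integrable fields $\sigma$, $\tau$, $e$, with values in $W$, $Y\otimes\R^n$, $Y$ respectively, satisfy
\begin{equation}\label{adjoint}
\sum_iB_i^*\partial_i\sigma+\Div\tau=e,
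\end{equation}
then
\begin{equation}\label{dualineq}
\int_Ug(\sigma)+\int_{\R^n\setminus U}g^+(\sigma)+\int\bigl(\e|\sigma|+L|\tau|+\delta|e|\bigr)\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\eta=\e/20$. By compactness there is $c_1>0$ such that
\[
|\B(\xi)^*P|\ge c_1|\xi|\qquad\text{whenever }|P|\le1\text{ and }\dist(P,\Sigma)\ge\eta .
\]
Put $L=2\e/c_1$ and
\[
\rho=|\sigma|+\frac L\e|\tau|+\frac\delta\e|e|.
\]
We may assume that $\int\rho=1$, so the last integral in \eqref{dualineq} equals $\e$.

Let $\sigma_t,\tau_t,e_t,\rho_t$ be the solutions of the heat equation with these initial data. For $t>0$ they are smooth, $\rho_t$ is positive, and \eqref{adjoint} continues to hold. Define
\[
P=\frac{\sigma_t}{\rho_t},\qquad T=\frac{L\tau_t}{\e\rho_t},\qquad Z=\frac{\delta e_t}{\e\rho_t},\qquad\Theta=(P,T).
\]
Then $|P|+|T|+|Z|\le1$. After division by $\rho_t$, equation \eqref{adjoint} reads
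\[
\B(\nabla\log\rho_t)^*P+\frac\e L\,T\,\nabla\log\rho_t
=\frac\e\delta Z-\sum_iB_i^*\partial_iP-\frac\e L\Div T .
\]
Since $\e/L=c_1/2$, on the open set $\Omega=\{(x,t):\dist(P,\Sigma)>\eta\}$ we get
\begin{equation}\label{elliptic}
|\nabla\log\rho_t|^2\le C_2\bigl(|\nabla\Theta|^2+1\bigr),
\end{equation}
with $C_2\ge1$ depending only on $\B$, $\e$ and $\delta$.

Put $b=\eta/C_2$ and
\[
w_1=\rho_t\bigl(\eta|\Theta|^2-b\log(1+\rho_t)-\eta t-4\eta\bigr),
\qquad w=\max\bigl(g(\sigma_t),w_1\bigr).
\]
We claim that $w$ is a subsolution of the heat equation for $t>0$.

Both $\rho_t$ and $\rho_t\Theta$ solve the heat equation, so
\[
(\partial_t-\Delta)\bigl(\rho_t|\Theta|^2\bigr)=-2\rho_t|\nabla\Theta|^2 .
\]
The second derivative of $s\mapsto s\log(1+s)$ is at most $1/s$. Hence, by \eqref{elliptic},
\[
(\partial_t-\Delta)w_1\le\rho_t\bigl(-2\eta|\nabla\Theta|^2+b|\nabla\log\rho_t|^2-\eta\bigr)\le0\qquad\text{in }\Omega .
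\]
The function $g(\sigma_t)$ is a continuous supremum of solutions, and thus a subsolution everywhere. So $w$ is a subsolution in $\Omega$. At a point outside $\Omega$ we have
\[
g(\sigma_t)=\rho_tg(P)\ge-2\eta\rho_t>-3\eta\rho_t\ge w_1,
\]
so $w=g(\sigma_t)$ near that point. This proves the claim.

As $w_1\le0$, we have $g(\sigma_t)\le w\le g^+(\sigma_t)$, and in particular $|w|\le2\rho_t$. Testing against large cut-off functions shows that $\int w(x,t)\,dx$ is non-increasing in $t$. At $t=1$ we have $\rho_1\le1$, so $w\ge-6\eta\rho_1$. Therefore
\begin{equation}\label{lower}
\int w(x,t)\,dx\ge-6\eta\qquad(0<t\le1).
\end{equation}

Where $\rho_t\ge\exp(2/b)$ we have $w_1\le-2\rho_t$, and so $w=g(\sigma_t)$. Elsewhere $w\le g^+(\sigma_t)\le g(\sigma_t)+2\exp(2/b)$. Use these bounds on $U$, and use $w\le g^+(\sigma_t)$ outside $U$. Since $\sigma_t\to\sigma$ in $L^1$ as $t\to0$, inequality \eqref{lower} gives
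\[
\int_Ug(\sigma)+\int_{\R^n\setminus U}g^+(\sigma)\ge-6\eta-2\exp(2/b)|U|.
\]
The right side is at least $-\e$ if $|U|<m_0=\frac14\e\exp(-2/b)$.
\end{proof}

From now on $\B$ is flexible, with $\OO$, $K$ and $c$ as in \eqref{flex}. Put $c_0=c^2/2$ and
\[
C(O)=\{B\in K:O\cdot B\le1-c_0\}\qquad(O\in\OO).
\]
Since $|B|\le1=|O|$, the vector $B$ in \eqref{flex} belongs to the compact convex set $C(O)$.

\begin{lemma}[Perturbation Lemma]\label{lempert}
Let $E\subseteq\R^n$ be null, let $O\in\OO$ and let $\e,\delta>0$. There are an open set $U\supseteq E$ and a Lipschitz map $u\colon\R^n\to Y$, smooth on $U$, such that $|u|\le\delta$ and
\[
\dist(O+\B u,K)\le\e\ \text{ almost everywhere},\qquad
\dist(O+\B u,C(O))\le\e\ \text{ on }U.
\]
\end{lemma}

\begin{proof}
We first find $u$ without the smoothness, and with both inequalities holding almost everywhere.

Take $L$ and $m_0$ from Lemma~\ref{lemdual}, and an open set $U\supseteq E$ with $|U|<m_0$. Let $D(x)$ be the closed $\e$-neighbourhood of $C(O)-O$ if $x\in U$, and of $K-O$ if $x\notin U$. In $L^\infty(\R^n;W\times(Y\otimes\R^n)\times Y)$ consider the weak* closed subspace
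\[
\mathcal L=\{(\B u,\nabla u,u):u\in W^{1,\infty}(\R^n;Y)\}
\]
and the weak* compact convex set
\[
\mathcal K=\{(w,G,z):w(x)\in D(x),\ |G(x)|\le L,\ |z(x)|\le\delta\text{ for almost all }x\}.
\]
We must show that they meet.

If they do not, the Hahn--Banach theorem gives $(\sigma,\tau,e)\in L^1$ that annihilates $\mathcal L$ and has negative supremum on $\mathcal K$. The first property implies \eqref{adjoint}. Put
\[
g(P)=\max_{B\in C(O)}P\cdot(B-O).
\]
This function is convex, positively homogeneous and $2$-Lipschitz. If $\B(\xi)^*P=0$ with $|\xi|=1$, then the vector $B$ of \eqref{flex} shows that $g(P)\ge0$. The support function of $D(x)$ is $g(P)+\e|P|$ for $x\in U$. For $x\notin U$ it is at least $g^+(P)+\e|P|$, because $K$ contains both $O$ and $C(O)$. So the supremum on $\mathcal K$ is at least the left side of \eqref{dualineq}. This contradicts Lemma~\ref{lemdual}.

It remains to smooth $u$. Take a locally finite smooth partition of unity $(\psi_i)$ on $U$, with compact supports in $U$. Let $u_i$ be a mollification of $u$ at a scale smaller than $\dist(\supp\psi_i,\partial U)$, and put
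\[
\tilde u=u+\sum_i\psi_i(u_i-u).
\]
We choose the scales so small that $\sum_i\|u_i-u\|_\infty\le\delta$ and $\sum_i\|\nabla\psi_i\|_\infty\|u_i-u\|_\infty$ is as small as we wish.

The partial sums converge uniformly and have uniformly bounded gradients. So $\tilde u$ is Lipschitz, and $\nabla\tilde u=\nabla u$ almost everywhere outside $U$. On $U$ the map $\tilde u=\sum\psi_iu_i$ is smooth and
\[
\B\tilde u=\sum_i\psi_i\B u_i+\sum_i\B(\nabla\psi_i)(u_i-u).
\]
The first sum lies in $D(x)$ by convexity, and we can make the second at most $\e$ in norm. Thus $\tilde u$ satisfies the lemma with $2\e$ and $2\delta$, which suffices.
\end{proof}

\begin{theorem}\label{thmB}
If $\B$ is flexible and $E\subseteq\R^n$ is null, then there is a bounded continuous map $u\colon\R^n\to Y$ such that $\B u$ is bounded and has a value at no point of $E$.
\end{theorem}

\begin{proof}
Partition $\OO$ into sets $\OO_1,\dots,\OO_q$, where $\OO_i$ lies within $c_0/4$ of a unit vector $N_i$. Then
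\begin{equation}\label{caps}
N_i\cdot(B-O)\le-c_0/2\qquad\text{for }O\in\OO_i,\ B\in C(O).
\end{equation}

We construct bounded continuous maps $u_j$ and decreasing open sets $G_j\supseteq E$, starting from $u_0=0$ and $G_0=\R^n$. The field $v_j=\B u_j$ will lie in $2K$ almost everywhere and will be continuous on $G_j$.

Once $u_j$ and $G_j$ are known, define for $x\in G_j$
\[
\varrho_j(x)=\sup\{r\le2^{-j}:B(x,r)\subseteq G_j,\ \diam v_j(B(x,r))\le2^{-j}\},
\]
and put $\varrho_j=0$ elsewhere. Let $r_j=\frac12\min_{i\le j}\varrho_i$. This function is $\frac12$-Lipschitz on $\R^n$ and positive on $G_j$. We shall ensure that
\begin{equation}\label{small}
|u_{j+1}-u_j|\le2^{-j}r_j\qquad\text{on }\R^n,
\end{equation}
and that for every $x\in E$
\begin{equation}\label{moves}
|v_{j+1}(x)-v_j(x)|\ge c_0/(4q)\qquad\text{for infinitely many }j .
\end{equation}

The steps are made in cycles of length $q$. At the start of cycle $t\ge0$ we assume that $v_{tq}\in sK$ almost everywhere, where $s=2-2^{-t}$. Let $\e>0$ be small.

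Since $v_{tq}$ is continuous on $G=G_{tq}$ and $K$ is the convex hull of $\OO$, we can find a locally finite smooth partition of unity $(\phi_\alpha)$ on $G$, with compact supports, and points $O_\alpha\in\OO$ such that
\[
\Bigl|v_{tq}-s\sum_\alpha\phi_\alpha O_\alpha\Bigr|\le\e\qquad\text{on }G.
\]
Let $\lambda_i$ be the sum of those $\phi_\alpha$ for which $O_\alpha\in\OO_i$.

For $i=1,\dots,q$ in turn, put $j=tq+i-1$ and proceed as follows. Take a locally finite smooth partition of unity $(\psi_\beta)$ on $G_j$, with compact supports in $G_j$. Enumerate the products $\phi_\alpha\psi_\beta$ with $O_\alpha\in\OO_i$ as $\chi_\nu$, and write $O_\nu$ for the corresponding $O_\alpha$. Thus $\sum_\nu\chi_\nu=\lambda_i$ on $G_j$. Apply Lemma~\ref{lempert} to $E$, $O_\nu$, $\e$ and a number $\delta_\nu\le2^{-\nu}$, obtaining a set $U_\nu$ and a map $z_\nu$. Define
\begin{align*}
u_{j+1}&=u_j+s\sum_\nu\chi_\nu z_\nu,\\
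G_{j+1}&=\{x\in G_j:x\in U_\nu\text{ whenever }x\in\supp\chi_\nu\}.
\end{align*}
By local finiteness, $G_{j+1}$ is an open set containing $E$ on which $u_{j+1}-u_j$ is smooth.

Take the $\delta_\nu$ so small that \eqref{small} holds and $s\sum_\nu|\B(\nabla\chi_\nu)z_\nu|\le\e$. When $\B$ is applied to the partial sums of the series, the results are uniformly bounded. We may therefore apply it term by term. Hence $v_{j+1}=v_j$ almost everywhere outside $G_j$, and
\begin{equation}\label{newv}
\Bigl|v_{j+1}-v_j-s\sum_\nu\chi_\nu\B z_\nu\Bigr|\le\e
\end{equation}
almost everywhere on $G_j$ and everywhere on $G_{j+1}$.

Each weight $\phi_\alpha$ is used in only one step of the cycle. So at almost every point of $G$, the field $v_{j+1}$ is within $(q+1)\e$ of $s$ times a convex combination of vectors of the form $O_\alpha$ and $O_\nu+\B z_\nu$. Each of these vectors is within $\e$ of $K$. Since $0$ is interior to $K$, for small $\e$ we have $v_{j+1}\in(2-2^{-t-1})K$ almost everywhere. The next cycle can then begin.

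By \eqref{caps} and \eqref{newv},
\[
N_i\cdot(v_{j+1}-v_j)\le-\tfrac12c_0\lambda_i+3\e\qquad\text{on }G_{j+1}.
\]
At each $x\in E$ we have $\lambda_i(x)\ge1/q$ for some $i$. If $3\e\le c_0/(4q)$, the inequality in \eqref{moves} thus holds at least once in every cycle.

By \eqref{small}, the maps $u_j$ converge uniformly to a map $u$ with $|u-u_j|\le2^{1-j}r_j$. The field $v=\B u$ is the weak* limit of the $v_j$, so it is bounded. Let $\phi\ge0$ be smooth, supported in the unit ball, with $\int\phi=1$. For $x\in E$ we have $r_j\le2r_j(x)$ on $B(x,r_j(x))$. Integration by parts and the definition of $r_j$ give
\[
\Bigl|\int\phi(y)\,v\bigl(x+r_j(x)y\bigr)\,dy-v_j(x)\Bigr|\le C2^{-j}.
\]
If $v$ had a value at $x$, the sequence $v_j(x)$ would converge, contrary to \eqref{moves}.
\end{proof}

\section{Proof of main result}\label{secmain}

Fix degrees $k_1,\dots,k_m\in\{1,\dots,n\}$. We regard an $m$-tuple of forms of these degrees as one field with values in $W=\bigoplus_i\Lambda^{k_i}\R^n$. It has a value at $x$ exactly when each of its members does.

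\begin{theorem}\label{thmforms}
Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $k_1=\dots=k_m=1$ and $m<n$;
\item[(b)] $m=1$ and $k_1=n-1$;
\item[(c)] $m=1$, $k_1=2$ and $n$ is odd.
\end{enumerate}
Then every tuple of bounded closed forms of these degrees has a value at some point of the compact null set $S$.

In every other case, for each null set $E\subseteq\R^n$ there is a tuple of bounded closed forms of these degrees that has a value at no point of $E$.
\end{theorem}

\begin{proof}
Let $\A$ and $\B$ be the exterior derivative acting on $W$ and on $Y=\bigoplus_i\Lambda^{k_i-1}\R^n$, respectively. For a unit vector $\xi$,
\[
\ker\A(\xi)=\operatorname{range}\B(\xi)=\xi\wedge Y .
\]
The orthogonal projection onto this space is $\alpha\mapsto\xi\wedge\iota_\xi\alpha$, where $\iota_\xi$ is contraction. Put
\[
\nu(\alpha)=\min_{|\xi|=1}|\iota_\xi\alpha|,
\]
so that $\Sigma(\A)=\{\alpha:\nu(\alpha)=0\}$. If $\nu$ vanishes identically, Theorem~\ref{thmA} applies.

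Suppose that it does not. For small $c>0$ the compact set
\[
\OO=\{\alpha\in W:|\alpha|=1,\ \nu(\alpha)\ge c\}
\]
is symmetric and has interior points relative to the sphere. Its convex hull therefore has $0$ in its interior. The reflection of $\R^n$ in $\xi^\perp$ acts on $W$ by
\[
\alpha\mapsto\alpha-2\,\xi\wedge\iota_\xi\alpha .
\]
This map preserves $\OO$, and it moves each point of $\OO$ by at least $2c$ along $\xi\wedge Y$. So $\B$ is flexible. Theorem~\ref{thmB} applies, and the forms it provides are exact, hence closed.

It remains to show that $\nu\equiv0$ precisely in cases (a)--(c). In those cases it is elementary that every tuple is annihilated by some unit vector.

A single form with $\nu>0$ exists in degree $n$, and in degree $2$ when $n$ is even. One also exists in each degree $k$ with $3\le k\le n-2$. To see this, cover $\{1,\dots,n\}$ by $k$-element sets $I$, any two of which have at most $k-2$ common elements, and put $\alpha=\sum_Idx_I$. The sets $I\setminus\{i\}$ are all distinct, so $\iota_\xi\alpha=0$ forces $\xi=0$.

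Such a cover is found as follows. Begin with as many disjoint consecutive blocks of length $k$ as possible. If at least two indices remain, add the set of the last $k$ indices. If exactly one remains, there are at least two blocks. In that case add a set consisting of the remaining index, one element of the first block and $k-2$ elements of the second.

We may therefore assume that each $k_i$ is $1$, or $n-1$, or $2$ with $n$ odd. If all are $1$ and (a) fails, we take $n$ independent $1$-forms. Otherwise some degree admits a form whose kernel is a single line. If (b) and (c) fail, then $m\ge2$, and we choose a second form that this line does not annihilate. In both situations $\nu>0$.
\end{proof}

Thus one bounded divergence-free vector field always has a value somewhere in $S$, whereas no null set has this property for pairs of such fields. The two criteria also decide some constraints that are not given by the exterior derivative.

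\begin{corollary}\label{corclassical}\
\begin{enumerate}
\item[(i)] Every divergence-free Lipschitz vector field $f\colon\R^n\to\R^n$ is differentiable at some point of $S$.
\item[(ii)] If $k\ge1$, $m<n$ and $f\in C^{k-1}(\R^n;\R^m)$ has Lipschitz derivative $D^{k-1}f$, then $D^{k-1}f$ is differentiable at some point of $S$.
\item[(iii)] For every null set $E$ there is a continuous map $u\colon\R^n\to\R^n$ whose symmetric gradient is bounded and has a value at no point of $E$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) Let $W$ be the space of trace-free matrices and let $\A$ be the curl applied to each row. Then $\ker\A(\xi)=\{a\otimes\xi:a\cdot\xi=0\}$. So $N\in\Sigma(\A)$ exactly when $N$ has a real eigenvector. This holds near any matrix with distinct real eigenvalues, and Theorem~\ref{thmA} applies to $Df$.

(ii) Let $W$ be the space of $\R^m$-valued symmetric $k$-tensors and let $\A$ be the curl in one index. Then $\ker\A(\xi)=\{a\otimes\xi^{\otimes k}:a\in\R^m\}$. Identify $N\in W$ with $m$ homogeneous polynomials of degree $k$. We have $N\in\Sigma(\A)$ exactly when these have a common real zero other than the origin. By the implicit function theorem this holds near the tuple $(x_ix_n^{k-1})_{i\le m}$. Now apply Theorem~\ref{thmA} to $D^kf$.

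(iii) Let $\sqrt n\,\OO$ be the set of symmetric orthogonal matrices. Then $\sqrt n\,K$ is the set of symmetric matrices of operator norm at most $1$. Given $O\in\OO$ and a unit vector $\xi$, put $\Pi=\mathrm{Id}-\xi\otimes\xi$ and
\[
B_\pm=\Pi O\Pi\pm n^{-1/2}\,\xi\otimes\xi .
\]
Both matrices lie in $K$ and differ from $O$ by a matrix of the form $a\otimes\xi+\xi\otimes a$. They are $2n^{-1/2}$ apart, so one of them satisfies \eqref{flex} with $c=n^{-1/2}$. Theorem~\ref{thmB} applies.
\end{proof}

We end by returning to Lipschitz maps. Write $N(f)$ for the set of points where $f$ is not differentiable; it is always a $G_{\delta\sigma}$ set. Zahorski's theorem says that on the line the sets $N(f)$ are exactly the null $G_{\delta\sigma}$ sets. For $m<n$ there is no description of the form ``$G_{\delta\sigma}$ and small'' for any notion of smallness that passes to subsets.

\begin{corollary}
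Let $1\le m<n$. There are a Lipschitz map $f\colon\R^n\to\R^m$ and a $G_{\delta\sigma}$ subset of $N(f)$ which is not equal to $N(g)$ for any Lipschitz map $g\colon\R^n\to\R^m$.
\end{corollary}

\begin{proof}
Theorem~\ref{thmforms}, applied to $n$ forms of degree one, gives real-valued Lipschitz functions $f_1,\dots,f_n$ with $S\subseteq\bigcup_iN(f_i)$. We regard them as maps into $\R^m$. The $G_{\delta\sigma}$ sets have the reduction property \cite[Theorem~22.16]{K}: there are disjoint $G_{\delta\sigma}$ sets $E_i\subseteq N(f_i)$ with $\bigcup_iE_i=\bigcup_iN(f_i)$.

Suppose that $E_i=N(g_i)$ for each $i$, with $g_i\colon\R^n\to\R^m$ Lipschitz. At each point of $S$ exactly one of the $g_i$ fails to be differentiable. Hence $g_1+\dots+g_n$ is differentiable at no point of $S$, contrary to case (a) of Theorem~\ref{thmforms}.
\end{proof}

\end{document}
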